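# An effective Ridout theorem on average, and $n^{2/3-o(1)}$ ones in the binary expansion of $\sqrt2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the first $n$ base-$b$ digits of a real algebraic number of degree $d\ge2$ contain $\gg(n/\log n)^{2/(d+1)}$ digit changes. The same bound follows for nonzero digits, where the exponent has been $1/d$ since the work of Bailey, Borwein, Crandall and Pomerance (2004). For quadratic numbers the exponent rises from $1/2$ to $2/3$. This answers a question of Erdős: if $n_k>ck^2$ for some $c>0$, then $\sum 2^{-n_k}$ is not quadratic. The bounds come from an effective, averaged form of Ridout's theorem in which the usual $\varepsilon$ may be a negative power of the digit position.

## 1. Introduction

Two counting functions measure how far an expansion is from being eventually constant.

**Definition 1.1.** Let $b\ge2$ be an integer, and let $a_1,a_2,\dots$ be the base-$b$ digits after the point of an irrational real number $\theta$. Put
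$$\mathrm{nz}(n)=\#\{k\le n:a_k\ne0\},\qquad \mathrm{dc}(n)=\#\{k\le n:a_k\ne a_{k+1}\}.$$
If $\theta$ is algebraic of degree $d$, let $\Gamma$ be the additive group generated by the differences of its conjugates. We call the rank $\rho$ of $\Gamma$ the *rank* of $\theta$. It satisfies $1\le\rho\le d-1$.

A long run of equal digits is a good rational approximation, so irrationality measures give lower bounds for both functions. The explicit inequality $|\pi-p/q|>q^{-6.0455}$ of Moor and Rieck [MR] yields $\mathrm{dc}(n)\gg\log n$ for $\pi$. Lowering the exponent helps little. The irrationality exponent of $\pi$ is now known to be $2$ [OA], and Yu [Y1, Y2] has proved Ridout's theorem for $\pi$. These theorems are ineffective, and what they give for digits is $\mathrm{dc}(n)/\log n\to\infty$.

Algebraic numbers have been in this position since Ridout [Ri]. Writing $\|x\|$ for the distance to the nearest integer, he proved $\|b^t\theta\|>b^{-\eta t}$ for each fixed $\eta>0$ and all $t$ beyond an unknown threshold. One would like a computable threshold, and an $\eta$ that tends to zero quickly with $t$. We obtain both, on average over $t$, for algebraic numbers. Table 1 compares the outcome with published bounds.

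| year | author | quantity | lower bound, up to a constant |
|---|---|---|---|
| 2004 | Bailey–Borwein–Crandall–Pomerance [BBCP] | $\mathrm{nz}$, base $2$ | $n^{1/d}$ |
| 2008 | Bugeaud–Evertse [BE] | $\mathrm{dc}$ | $(\log n)^{3/2}(\log\log n)^{-1/2}$ |
| 2010, 2012 | Kaneko [K1, K2] | $\mathrm{dc}$, special $\theta$ | $n^{1/d}$ |
| 2012 | Adamczewski–Faverjon [AF] | $\mathrm{nz}$, every base | $n^{1/d}$ |
| | this paper | $\mathrm{nz}$ and $\mathrm{dc}$ | $(n/\log n)^{2/(d+1)}$ |

*Table 1. Bounds for algebraic numbers of degree $d$. Kaneko assumes a divisibility condition on the minimal polynomial. Rivoal [Rv] and Vandehey [Va] improved the constant in the first row.*

### 1.1. Results

The main theorem allows signed digits.

> **Theorem 1.2.** Let $\theta$ be an irrational real algebraic number of rank $\rho$. Suppose that $\theta=\sum_{k\ge0}u_kb^{-k}$ with integers $u_k$ and $|u_k|\le B$. Then
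> $$\#\{1\le k\le n:u_k\ne0\}\ \ge\ c\,(n/\log n)^{2/(\rho+2)}\qquad(n\ge n_0),$$
> where $c=c(\theta)>0$ and $n_0=n_0(\theta,B)$ are effectively computable.

**Corollary 1.3.** For every real algebraic number of degree $d\ge2$ and every base, both $\mathrm{nz}(n)$ and $\mathrm{dc}(n)$ are $\gg(n/\log n)^{2/(\rho+2)}\ge(n/\log n)^{2/(d+1)}$ for large $n$.

For $\sqrt2$, $\sqrt[3]2$ and $\sqrt2+\sqrt3$ the exponents are $\frac23,\frac12,\frac12$, in place of $\frac12,\frac13,\frac14$.

**Corollary 1.4.** Let $d\ge2$, and let $n_1<n_2<\cdots$ be positive integers with
$$\limsup_{k\to\infty}\frac{n_k}{k^{(d+1)/2}\log k}=\infty .$$
Then $\sum_kb^{-n_k}$ is not algebraic of degree at most $d$.

Erdős [Er] proposed to show that $\sum2^{-n_k}$ is not quadratic when $n_k>ck^2$. The exponent $1/d$ just fails to decide this for an arbitrary $c>0$, and Corollary 1.4 settles it. The corollary also shows that $\sum_kb^{-k^l}$, for $l\ge2$, is transcendental or has degree at least $2l-1$.

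### 1.2. The Diophantine inequality

All three statements follow from the next one.

**Theorem 1.5.** For every irrational real algebraic $\theta$ of rank $\rho$ there is an effectively computable $C=C(\theta)\ge2$ with the following property. Let $b\ge2$, let $0<\eta\le1$, and let $W\ge C\eta^{-1}\log(2/\eta)$ be an integer. Then
$$\sum_{\substack{W<t\le C\eta^{-\rho/2}W\\ \|b^t\theta\|>b^{-\eta t}}}\frac1t\ \ge\ \frac14 .$$

### 1.3. What is new

The proof uses an interpolation determinant in the sense of Laurent [La], and several parts of it are borrowed.

- Weighted simplices of monomials, and the passage from an inequality on curves to interpolation, come from [OA].
- The extraction of powers of the base from such a determinant is due to Yu [Y1].
- The descent in Section 4 follows Faltings [Fa] and Faltings–Wüstholz [FW]. Its conclusion is a relative of Dyson's lemma as proved by Esnault and Viehweg [EV].

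Two further ideas produce the exponent. First, we use one variable for *each* digit position, although proofs of Roth type normally need widely separated weights. The separation is supplied by auxiliary variables, which carry nothing better than Dirichlet approximations. Second, the multiplicities decrease gradually at the edge of the set of interpolation points. A set of width $K$ then causes an error of order $K^{-2}$ instead of $K^{-1}$. This is the source of the $2$ in $2/(d+1)$.

### 1.4. Status of the result

The proof uses no computation and has not been formalised. Its external inputs are Faltings's product theorem, stated as Theorem 4.2, and standard facts about Hilbert functions and ample divisors. To our knowledge the exponent $1/d$ has not been improved before.

The result falls short of the expected linear growth of $\mathrm{nz}$ and $\mathrm{dc}$. It concerns algebraic numbers only, and we prove nothing new about $\pi$.

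### 1.5. Organisation

Section 2 outlines the argument. Sections 3 and 4 prove the interpolation statements. Section 5 defines the determinant, and Sections 6 and 7 bound its denominator and its size. Section 8 proves the results above. Section 9 comments on the limits of the method.

## 2. The proof in one page

Call $t$ a *gap position* if $\|b^t\theta\|\le b^{-\eta t}$.

1. **Approximations.** Each position $t$ gives a rational $r_t$ near $\theta$. At a gap position its denominator is $b^t$. Elsewhere Dirichlet's theorem provides one, at the price of a factor at most $b^{\eta t/2}$. We use all $t\in(W,RW]$, and many widely separated positions beyond.
2. **Points.** We interpolate at the points with coordinates $z+j(r_t-\theta)$, where $j\in\{0,1\}$ and $z$ runs through a box of width about $K$ in $\Gamma$. We take $R\asymp K^\rho$.
3. **Non-vanishing.** The consecutive positions separate any $R$ points with the same $j$, with no loss of volume. The distant positions account for the remaining factor of about $2$. This gives a nonzero determinant $\Delta$.
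4. **Denominator.** At the primes dividing $b$, the points with the same $j$ form a cluster.
5. **Size.** In each complex embedding, the points with $j=1$ nearly coincide with a translate of the points with $j=0$.
6. **Conclusion.** The main terms of the two estimates cancel, and the product formula compares the terms of order $\eta$.

Table 2 lists these terms. There $\Sigma$ is the sum of $1/(t-1)$ over the $t\in(W,RW]$ that are not gap positions.

| source | contribution, in a common unit |
|---|---|
| power of $b$ in the denominator | $\log2+1/W$ |
| Dirichlet factors, distant positions | $0.373\,\eta$ |
| Dirichlet factors, positions in $(W,RW]$ | $\eta\Sigma/2$ |
| binomial coefficients and heights | $O(\log(KW)/W)$ |
| smallness of the determinant | $-(1+\eta)(1-O(K^{-2}))\log2$ |

*Table 2. The total is non-negative. With $K\asymp\eta^{-1/2}$ this forces $\Sigma\ge\frac12$.*

## 3. Interpolation on a line

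Fix integers $W\ge1$ and $R\ge2$, and put $T=RW$. The variables $X_t$ are indexed by $I=I_0\cup I_1$, where
$$I_0=\{W+1,\dots,T\},\qquad I_1=\{t_1<\dots<t_s\},\quad t_1>T.$$
Write $m=|I_0|$ and $M=m+s$. Put $t^-=t-1$ for $t\in I_0$ and $t^-=t$ for $t\in I_1$. For $\alpha\in\mathbb N^I$ let
$$|\alpha|=\sum\alpha_t,\qquad w(\alpha)=\sum t\alpha_t,\qquad w^-(\alpha)=\sum t^-\alpha_t .$$

We call $w(\alpha)$ the *weight* of $\alpha$. The *degree* of a polynomial is the largest $w^-(\alpha)$ among its monomials. Its *order* at a point is the least weight in its Taylor expansion there. We write $\mathbf 1=(1,\dots,1)$.

**Lemma 3.1.** Let $P_1,\dots,P_R\in\mathbb C^I$ have distinct projections to $\mathbb C^{I_0}$, lying on a line parallel to $\mathbf1$. For every $x\ge0$, the Taylor coefficients of weight at most $x$ at these points can be prescribed arbitrarily by a polynomial of degree at most $x+T$.

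*Proof.* Suppose first that $I_1$ is empty. Translations preserve the degree, so we may assume $P_k=z_k\mathbf1$. Put
$$y_t=X_t-X_{t+1}\quad(W<t<T),\qquad G=\prod_k(X_T-z_k).$$
Each $y_t$ has degree $t$, and order $t$ at every $P_k$. The polynomial $G$ has order $T$ at every $P_k$.

Let $\mathcal J$ be the ideal of polynomials of order greater than $x$ at all the points. By the Chinese remainder theorem, it suffices to show that every polynomial is congruent modulo $\mathcal J$ to one of degree at most $x+T$. We use induction on the ordinary degree.

The monomials $y^\beta X_{W+1}^e$ form a basis of the polynomial ring, and such a monomial has degree $w(\beta)+We$. Suppose that this exceeds $x+T$. Substitute $X_{W+1}=X_T+\sum y_t$. Every $t$ exceeds $W$, so we obtain monomials $y^{\beta'}X_T^{e'}$ with $w(\beta')+We'>x+T$.

Write $e'=Rk+k'$ with $0\le k'<R$. Then $w(\beta')+Tk>x$, so $y^{\beta'}X_T^{k'}G^k\in\mathcal J$. This polynomial differs from $y^{\beta'}X_T^{e'}$ by terms of smaller ordinary degree, which completes the induction.

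In general, seek $f=\sum_\nu f_\nu X^\nu$, where $\nu\in\mathbb N^{I_1}$, $w(\nu)\le x$, and $f_\nu$ involves only the variables of $I_0$. Expand $f$ at $P_k$ in the variables of $I_1$. The coefficient of index $\nu$ is $f_\nu$ plus a combination of the $f_{\nu'}$ with $\nu'>\nu$. So we can choose the $f_\nu$ in order of decreasing weight, applying the first case with $x-w(\nu)$ in place of $x$. ∎

## 4. Interpolation on two lines

**Proposition 4.1.** Let $s\ge1$, let $\mathcal Z$ be a finite set, and let $0<h_z\le1<h$ for $z\in\mathcal Z$. Assume
$$R\le\sum_{z}h_z^{\,e}<\frac R2\,h^e\qquad(s\le e\le M).\tag{4.1}$$
There is a number $C_0>T$, depending only on $W,R,s,h$ and the $h_z$, with the following property. Let $t_1\ge C_0$ and $t_{i+1}\ge C_0t_i$. Let $P_{z,j}\in\mathbb C^I$, for $z\in\mathcal Z$ and $j\in\{0,1\}$, be points such that

- each coordinate takes pairwise distinct values on them;
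- for each $j$, the projections of the $P_{z,j}$ to $\mathbb C^{I_0}$ lie on a line parallel to $\mathbf1$.

Then, for infinitely many integers $N$, the Taylor coefficients of weight less than $Nh_z$ at all the points $P_{z,j}$ can be prescribed arbitrarily by a polynomial of degree at most $Nh$.

We need the product theorem in the following form. See [Fa, §3], and [Ev, Theorem 1 and the Corollary] for explicit constants.

**Theorem 4.2 (Faltings).** Given $k,s\ge1$ and $\iota>0$, there is a number $C_1$ with the following property. Let $g\ne0$ be a polynomial on $\mathbb C^k\times\mathbb C^s$. Suppose that its ordinary degree is at most $D_0$ in the first $k$ variables together, and at most $D_i$ in the $i$-th remaining variable, where $D_{i-1}\ge C_1D_i$. Suppose that, at every point of an irreducible curve, each monomial in the Taylor expansion of $g$ satisfies
$$\frac{|\beta_0|}{D_0}+\frac{\beta_1}{D_1}+\dots+\frac{\beta_s}{D_s}\ge\iota .$$
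Then the curve lies in a proper subvariety $V_0\times V_1\times\dots\times V_s$, with irreducible factors of degree at most $C_1$.

*Proof of Proposition 4.1.* After slightly increasing the $h_z$ and decreasing $h$, we may assume that these numbers are rational. Write $\mu=(z,j)$ and $h_\mu=h_z$. Choose rationals $1<h''<h'<h$ such that (4.1) holds with $h''$ in place of $h$. Then choose $\varepsilon>0$ with
$$h''+\varepsilon\le h'\bigl(1-2\varepsilon/\min h_z\bigr).\tag{4.2}$$

*Step 1: an inequality for curves.* Let $\mathcal C\subset\mathbb C^I$ be an irreducible curve. With $p$ running over its smooth projective model, put
$$\delta=\sum_p\max\Bigl(0,\max_t\frac{-\operatorname{ord}_pX_t}{t^-}\Bigr),\qquad \tau_\mu=\sum_{p\mapsto P_\mu}\min_t\frac{\operatorname{ord}_p(X_t-P_{\mu,t})}{t}.$$
Suppose that $f$ does not vanish identically on $\mathcal C$, and that for each $\mu$ it agrees on $\mathcal C$ with a polynomial of order at least $x_\mu$ at $P_\mu$. Counting zeros and poles gives
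$$\sum_\mu x_\mu\tau_\mu\le\delta\deg f.\tag{4.3}$$
We claim that, if $C_0$ is large enough, every curve satisfies
$$\sum_\mu h_\mu\tau_\mu\le h'\delta.\tag{4.4}$$

Let $\mathcal C$ violate (4.4). Applying (4.3) to a non-constant $X_t-P_{\mu,t}$ gives $\tau_\mu\le\delta$ for each $\mu$. Hence $\mathcal C$ contains at least two of the points, and no coordinate is constant on it.

Let $Z\subset\mathbb C^{I_0}$ be an irreducible variety that contains the projection of $\mathcal C$ and has ordinary degree at most $\Omega$. Its dimension $k$ is at least $1$. In Steps 2 and 3 we find a proper irreducible subvariety of $Z$ that still contains this projection. Its degree, and the value of $C_0$ that we need, are bounded in terms of $\Omega$ and the data of the proposition. Starting from $Z=\mathbb C^{I_0}$, at most $m$ repetitions reduce $Z$ to a point. That contradiction proves (4.4).

*Step 2: an auxiliary polynomial.* Put $Y=Z\times\mathbb C^{I_1}$ and $e=k+s$. Let $H_\infty(x)$ be the dimension of the space of restrictions to $Y$ of polynomials of degree at most $x$. Let $H_\mu(x)$ be the dimension of $\mathbb C[Y]$ modulo the polynomials of order greater than $x$ at $P_\mu$.

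These are cumulative Hilbert functions of graded quotients of a weighted polynomial ring. Each is therefore asymptotic to a constant times a power of $x$, and $H_\infty(x)\sim\lambda_\infty x^e$ with $\lambda_\infty>0$. By Lemma 3.1, any $R$ points with the same $j$ satisfy
$$\sum H_\mu(x)\le H_\infty(x+T).$$
So the limits $\lambda_\mu=\lim H_\mu(x)/x^e$ exist, and any $R$ of them with the same $j$ have sum at most $\lambda_\infty$.

By (4.1), the numbers $Rh_z^e/\sum_{z'}h_{z'}^e$ lie in $[0,1]$, and they add up to $R$. They thus form a convex combination of indicator functions of $R$-element sets. It follows that
$$\sum_\mu\lambda_\mu h_\mu^e\le\frac{2\lambda_\infty}R\sum_zh_z^e<\lambda_\infty h''^{\,e}.$$
For large $N$ there is therefore a polynomial $f$ of degree at most $Nh''$, not identically zero on $Y$, which for each $\mu$ agrees on $Y$ with a polynomial of order greater than $Nh_\mu$ at $P_\mu$.

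*Step 3: descent.* Choose a general linear map $\xi=(\xi_1,\dots,\xi_k):Z\to\mathbb C^k$. It is finite of degree at most $\Omega$, and $|X_t|=O(1+|\xi|)$ on $Z$. Each $X_t$ with $t\in I_0$ satisfies on $Z$ an irreducible equation $F_t(\xi,X_t)=0$, monic in $X_t$ and of ordinary degree at most $\Omega$. The polynomial
$$G=\prod_{t\in I_0}\frac{\partial F_t}{\partial X_t}(\xi,X_t)$$
is not identically zero on $Z$. If it vanishes on the projection of $\mathcal C$, take a component of $Z\cap\{G=0\}$ containing that projection. Its degree is at most $m\Omega^2$.

Otherwise $\xi$ and the variables of $I_1$ are local coordinates on $Y$ at a general point of $\mathcal C$. Differentiating the equations $F_t=0$ shows that each $G\,\partial/\partial\xi_l$ is the restriction of a polynomial vector field with coefficients of ordinary degree at most $m\Omega$. This field preserves the ideal of $Y$. It raises degrees and lowers orders by at most $\Omega'=m\Omega T$.

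Apply to $f$ at most $\varepsilon N/\Omega'$ of these fields, and derivatives of total weight at most $\varepsilon N$ in the variables of $I_1$. The result has degree at most $N(h''+\varepsilon)$. On $Y$ it has order at least $N(h_\mu-2\varepsilon)$ at each $P_\mu$. By (4.2), (4.3) and the failure of (4.4), it vanishes on $\mathcal C$.

Let $g\in\mathbb C[\xi,X_{t_1},\dots,X_{t_s}]$ be the norm of $f|_Y$. It is nonzero, and it is a multiple of $f$ in $\mathbb C[Y]$. Its degrees are at most
$$D_0=\lceil\Omega Nh\rceil,\qquad D_i=\lceil\Omega Nh/t_i\rceil.$$
The previous paragraph gives the hypothesis of Theorem 4.2, with $\iota=\varepsilon/(2\Omega\Omega'h)$, at a general point of the image of $\mathcal C$. The hypothesis is a closed condition, so it holds along the whole image.

If $C_0\ge2C_1$ and $N$ is large, this image lies in a proper product $V_0\times\dots\times V_s$. No coordinate is constant on $\mathcal C$, so $V_1=\dots=V_s=\mathbb C$. Hence $V_0$ lies in a hypersurface of degree at most $C_1$. The inverse image of that hypersurface cuts $Z$ properly, and one component of the intersection is the required subvariety. This proves (4.4).

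*Step 4: from curves to interpolation.* Compactify $\mathbb C^I$ to the weighted projective space $\mathbb P$ with weights $1$ and $t^-$, $t\in I$. Take $N_0$ sufficiently divisible. Let $\mathcal I$ be the product over $\mu$ of the ideals
$$\bigl((X_t-P_{\mu,t})^{N_0h_\mu/t}:t\in I\bigr).$$
On the blow-up of $\mathcal I$, let $E$ be the exceptional divisor and $L$ the pull-back of the $\mathbb Q$-Cartier class $\mathcal O(1)$.

The strict transform of an affine curve has intersection number $\delta$ with $L$ and $N_0\sum h_\mu\tau_\mu$ with $E$. Curves at infinity miss $E$, and contracted curves meet $-E$ positively. So $N_0h'L-E$ is nef by (4.4). The class $aL-E$ is ample for large $a$, and hence so is the intermediate class $N_0hL-E$.

For large $k$, the direct image of $\mathcal O(-kE)$ is $\mathcal I^k$ and its higher direct images vanish [Lz, Lemma 5.4.24]. Serre vanishing now gives $H^1(\mathbb P,\mathcal I^k(kN_0h))=0$ for large $k$. Thus the polynomials of degree at most $kN_0h$ map onto $\mathcal O/\mathcal I^k$. Every element of $\mathcal I^k$ has order at least $kN_0h_\mu$ at $P_\mu$, so the proposition holds with $N=kN_0$. ∎

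## 5. The determinant

Let $\theta,b,\eta,W$ be as in Theorem 1.5. The constants $c_0,c_1,\dots$ are at least $1$, depend only on $\theta$, and are effectively computable. In particular, $c_0$ is a positive integer such that $c_0\theta$ is an algebraic integer. Let $F\subset\mathbb C$ be the field generated by the conjugates of $\theta$.

### 5.1. The profile

Fix a basis of $\Gamma$, and let $|z|_\Gamma$ be the maximum norm in that basis. Let $v_0$ be the largest value of $|\theta'-\theta|_\Gamma$ over the conjugates $\theta'$. Put $K=\lceil20v_0\eta^{-1/2}\rceil$, and define $\psi:\Gamma\to[0,1]$ by
$$\sqrt{\psi(z)}=\min\bigl(1,\ \max(0,\ 10\rho+1-|z|_\Gamma/K)\bigr).$$
Let $\mathcal Z$ be the set where $\psi>0$, and put
$$\Psi=\sum_z\psi(z),\qquad R=\lfloor\Psi\rfloor,\qquad\kappa=\frac{2\Psi}R,\qquad\Lambda=\frac1\Psi\sum_z\psi(z)\log\psi(z).$$

We have $\psi=1$ on the box $|z|_\Gamma\le10\rho K$. The set $\mathcal Z$ is larger than this box by a factor at most $(1+1/(10\rho))^\rho<1.11$. Therefore
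$$400\le R\le c_1\eta^{-\rho/2},\qquad |\mathcal Z|\le1.11\,\Psi,\qquad -\Lambda\le0.05,\qquad \log\kappa-\Lambda\le0.746.\tag{5.1}$$

### 5.2. The points

For a position $t$, put $Q_t=1$ if it is a gap position and $Q_t=b^{\eta t/2}$ otherwise. By the definition in the first case, and Dirichlet's theorem in the second, there are integers $p_t,q_t$ with
$$1\le q_t\le Q_t,\qquad r_t:=\frac{p_t}{q_tb^t},\qquad |r_t-\theta|\le\frac{Q_t}{q_t}\,b^{-(1+\eta)t}.\tag{5.2}$$

For $z\in\mathcal Z$ and $j\in\{0,1\}$ let
$$P_{z,j}=\bigl(z+j(r_t-\theta)\bigr)_{t\in I}\in F^I .$$
Elements of $\Gamma$ have trace zero. So $r_t-\theta\in\Gamma$ would force $r_t$ to be the mean of the conjugates of $\theta$. This is impossible for $t>W$ once $C$ is large, because $|r_t-\theta|\le2^{-t}$. Each coordinate therefore separates the points, and both conditions on the points in Proposition 4.1 hold.

For $s\ge1$, define $h_z$ and $h$ by
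$$h_z=\psi(z)^{1/M},\qquad h^s=\frac2R\sum_z\psi(z)^{s/M}+\frac1s .$$
Then (4.1) holds, and $h^M\to\kappa$ as $s\to\infty$. Choose $I_1$ as in Proposition 4.1, with $t_1\ge M$. This is legitimate because $C_0$ does not depend on the points.

For the values of $N$ given by the proposition, consider the matrix with entries
$$\binom\alpha\beta P_{z,j}^{\,\alpha-\beta}.$$
Its rows are indexed by $(z,j,\beta)$ with $w(\beta)<Nh_z$, and its columns by $\alpha$ with $w^-(\alpha)\le Nh$. Its $\mathcal N$ rows are linearly independent. Choose $\mathcal N$ columns that give a nonzero determinant $\Delta\in F$.

### 5.3. Mean values

Let $\mathbf A$ be the sum of the $\alpha$ over the chosen columns, and $\mathbf B$ the sum of the $\beta$ over the rows. Put
$$\gamma=\mathbf A-\mathbf B,\qquad V=\frac{N^M}{M!\prod_{t\in I}t},\qquad U=\frac{\mathcal NN}M .$$
The entries of $\gamma$ are non-negative, since $\Delta\ne0$.

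We let $N\to\infty$ first and $s\to\infty$ afterwards, with $\theta,b,\eta,W$ fixed. The symbol $o(1)$ denotes a quantity whose upper limit in absolute value, as $N\to\infty$, tends to zero as $s\to\infty$. The symbol $\sim$ refers to $N\to\infty$ with $s$ fixed.

**Lemma 5.1.**

(a) For $t\in I_0$,
$$\frac{\mathbf A_t}U=\frac1{t-1}+o(1),\qquad \frac{\gamma_t}U=\frac1{t(t-1)}+o(1).$$

(b) $w^-(\mathbf A)/U=M-1+\log\kappa+o(1)$ and $w(\mathbf B)/U=M-1+\Lambda+o(1)$.

(c) $\sum_{t\in I_1}t\gamma_t/U=\log\kappa-\Lambda+o(1)$.

(d) Fix $p>0$. A subset of $\mathbb N^I$ with $\sim pV$ elements has mean weight at least $(M-1+\log p+o(1))N/M$.

*Proof.* On the simplex $x_i\ge0$, $\sum x_i\le1$ in $\mathbb R^M$, each $x_i$ and $1-\sum x_i$ has mean $1/(M+1)$ and mean square at most $2/M^2$. As $N\to\infty$, the lattice points of each of our simplices become equidistributed in it.

The point $P_{z,j}$ carries $\sim\psi(z)V$ rows. In units of $N/M$, these rows give $t\beta_t$ the mean $1+o(1)$, and $w(\beta)$ the mean
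$$\frac{M^2}{M+1}\psi(z)^{1/M}+o(1)=M-1+\log\psi(z)+o(1).$$

Since $\prod_{t\in I_0}t/(t-1)=R$, there are $\sim Rh^MV$ columns in all. We use $\sim2\Psi V$ of them, so we omit a proportion $o(1)$. By the Cauchy–Schwarz inequality, the omission changes the means of $t^-\alpha_t$ and of $Nh-w^-(\alpha)$ by $o(1)$ units. Both means are therefore $1+o(1)$ units. As $Mh=M+\log\kappa+o(1)$, this proves (a) and (b).

For (c), subtract the two formulas in (b). Each of the $m$ indices in $I_0$ contributes $o(1)$ to the difference.

For (d), attach a unit cube to each element of the set. This changes the mean weight by an amount independent of $N$. Among subsets of the positive orthant with volume $pV$, the simplex $w\le p^{1/M}N$ has the least mean weight, namely $\frac M{M+1}p^{1/M}N$. ∎

### 5.4. Expanding around clusters

**Lemma 5.2.** Write each point as $P_\mu=x_\mu+y_\mu$. Then $\Delta$ is a sum of $e^{o(U)}$ terms of the form
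$$\pm\prod_{(\mu,\beta)}\binom\alpha\nu\binom\nu\beta x_\mu^{\,\alpha-\nu}y_\mu^{\,\nu-\beta}.$$
In each term the rows $(\mu,\beta)$ are matched bijectively with the chosen columns $\alpha$, and each row has an exponent $\nu$ with $\beta\le\nu\le\alpha$. Rows with the same $x_\mu$ have different exponents $\nu$. The same holds for any conjugate of $\Delta$ and the conjugate points.

*Proof.* By Taylor's formula, row $(\mu,\beta)$ is the sum over $\nu$ of $\binom\nu\beta y_\mu^{\nu-\beta}$ times the vector $\bigl(\binom\alpha\nu x_\mu^{\alpha-\nu}\bigr)_\alpha$. Expand by multilinearity. A determinant in which a pair $(x_\mu,\nu)$ occurs twice is zero. Expanding the remaining determinants gives $e^{O(\mathcal N\log N)}$ terms, for fixed $s$. ∎

## 6. The denominator of $\Delta$

**Proposition 6.1.** There is an integer $D\le(\log2+1/W+o(1))U$ such that
$$c_0^{|\gamma|}\,b^D\prod_tq_t^{\gamma_t}\cdot\Delta$$
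is an algebraic integer.

*Proof.* Apply Lemma 5.2 with $x_{z,j}=(jr_t)_t$ and $y_{z,j}=(z-j\theta)\mathbf1$. A nonzero term is the product of an integer, at most $|\gamma|$ factors $z-j\theta$, and a monomial $\prod r_t^{g_t}$. Here $g=\mathbf A-\sum\nu$, so $0\le g\le\gamma$. It remains to bound $w(g)$.

For each $j$ there are $\sim\Psi V$ rows, and their exponents $\nu$ are distinct. Lemma 5.1(d) gives
$$\frac1U\,w\Bigl(\sum\nu\Bigr)\ge M-1+\log\Psi+o(1).$$
By Lemma 5.1(a) and (b),
$$\frac{w(\mathbf A)}U=M-1+\log\kappa+\sum_{t\in I_0}\frac1{t-1}+o(1)\le M-1+\log(2\Psi)+\frac1W+o(1).$$
Subtract these estimates, and let $D$ be the largest $w(g)$ that occurs. ∎

## 7. The size of $\Delta$

We first estimate the effect of translating the profile. The inequality behind this is a classical one for the Jensen–Shannon divergence; see [To].

**Lemma 7.1.** Let $v\in\Gamma$ with $|v|_\Gamma\le v_0$, and put $\chi(\zeta)=\psi(\zeta)+\psi(\zeta-v)$. Then
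$$\frac1{2\Psi}\sum_{\zeta\in\Gamma}\chi(\zeta)\log\chi(\zeta)-\Lambda\ \ge\ \Bigl(1-\frac\eta{100}\Bigr)\log2 .$$

*Proof.* Let $p,p'\ge0$ with $p+p'>0$, and put $y=(p-p')/(p+p')$. Then
$$(p+p')\log(p+p')-p\log p-p'\log p'=(p+p')\Bigl(\log2-\sum_{k\ge1}\frac{y^{2k}}{2k(2k-1)}\Bigr).$$
The series is at most $y^2\log2$, and $(p+p')y^2\le2(\sqrt p-\sqrt{p'})^2$.

Take $p=\psi(\zeta)$ and $p'=\psi(\zeta-v)$, and sum over $\zeta$. The left side of the lemma is then at least
$$\Bigl(1-\frac1\Psi\sum_\zeta\bigl(\sqrt{\psi(\zeta)}-\sqrt{\psi(\zeta-v)}\bigr)^2\Bigr)\log2 .$$
The last sum has at most $2|\mathcal Z|\le3\Psi$ nonzero terms. Each is at most $v_0^2/K^2\le\eta/400$. ∎

**Proposition 7.2.** For every automorphism $\sigma$ of $F$,
$$\log\bigl(c_0^{|\gamma|}|\sigma\Delta|\bigr)\le\sum_t\gamma_t\log\frac{Q_t}{q_t}+U\Bigl(-(1+\eta)\Bigl(1-\frac\eta{100}\Bigr)\log2\,\log b+c_3\frac{\log(KW)}W+o(1)\Bigr).$$

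*Proof.* Put $v=\sigma^{-1}\theta-\theta$. Then $\sigma P_{z,j}=x_{z,j}+y_{z,j}$, where
$$x_{z,j}=\sigma(z+jv)\mathbf1,\qquad y_{z,j}=\bigl(j(r_t-\theta)\bigr)_t .$$
Consider a nonzero term in Lemma 5.2, and put $g=\sum\nu-\mathbf B$, so that $0\le g\le\gamma$.

For each $\zeta\in\Gamma$ there are $\sim\chi(\zeta)V$ rows with $z+jv=\zeta$, and their exponents $\nu$ are distinct. Lemma 5.1(b), (d) and Lemma 7.1 give
$$w(g)\ge\Bigl(\Bigl(1-\frac\eta{100}\Bigr)\log2+o(1)\Bigr)U .$$
By (5.2), the factors $y_\mu^{\nu-\beta}$ contribute at most
$$b^{-(1+\eta)w(g)}\prod_t(Q_t/q_t)^{\gamma_t}.$$

The factors $x_\mu^{\alpha-\nu}$, together with $c_0^{|\gamma|}$, contribute at most $(c_2K)^{|\gamma|}$. For the binomial coefficients, the expansion of $(1+1/t+1/t)^{\alpha_t}$ gives
$$\binom{\alpha_t}{\nu_t}\binom{\nu_t}{\beta_t}\le(1+2/t)^{\alpha_t}\,t^{\,\alpha_t-\beta_t}.$$
The logarithm of all these remaining factors is therefore at most
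$$\sum_{t\in I}\Bigl(\gamma_t\log(c_2Kt)+\frac{2\mathbf A_t}t\Bigr).$$

By Lemma 5.1(a), the indices in $I_0$ contribute at most
$$\Bigl(\sum_{t>W}\frac{\log(c_2Kt)+2}{t(t-1)}+o(1)\Bigr)U\le\Bigl(c_3\frac{\log(KW)}W+o(1)\Bigr)U .$$
On $I_1$, Lemma 5.1 gives $\sum t\gamma_t=O(U)$ and $\sum t\mathbf A_t=O(MU)$. Every $t\in I_1$ is at least $M$, so these indices contribute $o(U)$. The logarithm of the number of terms is also $o(U)$. ∎

## 8. Proof of the theorems

*Proof of Theorem 1.5.* The algebraic integer of Proposition 6.1 is nonzero, so one of its conjugates has modulus at least $1$. Apply Proposition 7.2 to that conjugate. The factors $q_t$ cancel.

By Lemma 5.1(a), (c) and (5.1),
$$\frac1{U\log b}\sum_t\gamma_t\log Q_t\le\frac\eta2\,\Sigma+0.373\,\eta+o(1),$$
where $\Sigma$ is the sum of $1/(t-1)$ over those $t\in I_0$ that are not gap positions. Divide by $U\log b$ and pass to the limit. We obtain
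$$(1+\eta)\Bigl(1-\frac\eta{100}\Bigr)\log2\le\log2+\frac\eta2\,\Sigma+0.373\,\eta+c_4\frac{\log(KW)}W .\tag{8.1}$$
Neither $s$, nor the distant positions, nor $N$ appears in (8.1). This is why the result is effective.

The left side of (8.1) is at least $\log2+0.679\,\eta$. The last term is at most $0.05\,\eta$ when $W\ge C\eta^{-1}\log(2/\eta)$, for a computable $C=C(\theta)$. Hence
$$\Sigma\ge2(0.679-0.373-0.05)>\tfrac12 .$$
Finally $1/t\ge\frac12\cdot1/(t-1)$, and $R\le C\eta^{-\rho/2}$ if $C\ge c_1$. ∎

*Proof of Theorem 1.2.* For large $n$ put
$$\eta=\Bigl(\frac{6C^2\log n}n\Bigr)^{2/(\rho+2)},\qquad W=\lceil C\eta^{-1}\log(2/\eta)\rceil .$$
Beyond a computable $n_0$ we have $\eta\le1$, $\log(2/\eta)\le\log n$ and $2^{\eta W}\ge2B$.

Let $t>W$. If $u_k=0$ for all $k$ with $t<k\le(1+2\eta)t$, then
$$\|b^t\theta\|\le2Bb^{-2\eta t}\le b^{-\eta t}.$$
So each $t$ counted in Theorem 1.5 has an index $k$ in this interval with $u_k\ne0$. This index satisfies
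$$k\le3C\eta^{-\rho/2}W\le6C^2\eta^{-1-\rho/2}\log n=n .$$

For a fixed $k$, the sum of $1/t$ over the integers $k/(1+2\eta)\le t<k$ is at most $2\eta$. By Theorem 1.5 there are thus at least $1/(8\eta)$ such indices $k$. ∎

*Proof of Corollary 1.3.* For $\mathrm{nz}$, apply Theorem 1.2 to the ordinary expansion. For $\mathrm{dc}$, apply it to $(b-1)\theta$. This number has the same rank as $\theta$, and it differs by an integer from $\sum_{k\ge1}(a_{k+1}-a_k)b^{-k}$. ∎

*Proof of Corollary 1.4.* The sum is irrational, since its expansion is infinite and contains arbitrarily long runs of zeros. If it were algebraic of degree at most $d$, then Corollary 1.3 at $n=n_k$ would give $k\gg(n_k/\log n_k)^{2/(d+1)}$. This implies $n_k\ll k^{(d+1)/2}\log k$, contrary to the hypothesis. ∎

## 9. Limits of the method

The remarks in this section are not proved and are not used above.

Two requirements determine the exponent. Translating the profile costs about $K^{-2}$, so we need about $\eta^{-\rho/2}$ points and a range of positions of that ratio. Heights cost about $(\log W)/W$, so the range must begin beyond $1/\eta$. An exponent independent of the degree would prove that $\sum_kb^{-k^l}$ is transcendental for large $l$. It would require a configuration whose size does not grow exponentially with the rank, and we know of none.

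For $\pi$, the periods of the exponential function would have to replace $\Gamma$. In the determinants of [OA, Y1] they enter through Taylor coefficients of the logarithm. The denominators of those coefficients appear to cost more than a margin $\eta=n^{-c}$ can pay for.
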